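# Polynomial bounds for critical sets of elliptic equations with Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $n\ge3$ and $k=n-2$. Let $u$ be a nonconstant solution of
$$\operatorname{div}(A\nabla u)=0\quad\text{in }B_2\subset\mathbb R^n,$$
where $A$ is symmetric and $\Lambda$-Lipschitz, and $\Lambda^{-1}\le A\le\Lambda$. Put
$$\mathcal C=\{\nabla u=0\},\qquad N=2+\log\frac{\sup_{B_2}|\nabla u|}{\sup_{B_1}|\nabla u|}.$$

**Previous results.** Lin [Li] conjectured that the singular set $\{u=|\nabla u|=0\}$ has $(n-2)$-dimensional measure $O(N^2)$. The conjecture was restated for $\mathcal C$ in [LM].

- For harmonic functions, Foster obtained $N^{C\log N}$ (see [SZ]). Shen and Zhuge [SZ] obtained $N^2\log^2N$ by an argument that relies on analyticity. The preprint [S] announces sharp bounds for harmonic functions.
- For smooth coefficients, finiteness was proved in [HHL, HHHN]. The best explicit bound I know for Lipschitz, or even $C^\infty$, coefficients is $e^{CN^2}$, due to Naber and Valtorta [NV]. See [HJ] for Hölder coefficients. For nodal sets, in contrast, Logunov [Lo] proved a polynomial bound.
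- Logunov and Malinnikova [LM] proved that smallness of $\nabla u$ propagates from sets of dimension greater than $n-1-c_n$, for a small $c_n>0$. Their Question 1 asks whether dimension greater than $n-2$ suffices.

**Theorem 1.** *There are $\alpha=\alpha(n)$ and $C=C(n,\Lambda)$ such that, for all $r>0$,*
$$|\{x\in B_1:\operatorname{dist}(x,\mathcal C)<r\}|\le CN^\alpha r^2 .$$
*In particular, $\mathcal H^{n-2}(\mathcal C\cap B_1)\le CN^\alpha$.*

**Corollary.** *On a closed smooth Riemannian $n$-manifold, an eigenfunction with $-\Delta\varphi=E\varphi$, $E\ge1$, satisfies $\mathcal H^{n-2}\{\varphi=|\nabla\varphi|=0\}\le CE^{\alpha'(n)}$.*

To see this, apply Theorem 1 to $e^{\sqrt E s}\varphi(x)$, for which $N\le C\sqrt E$ by [DF].

**Theorem 2.** *Let $\varsigma>n-2$, and let $X\subset B_1$ have Hausdorff content $\mathcal H^\varsigma_\infty(X)\ge m>0$. There are $C$ and $\vartheta\in(0,1)$, depending only on $n,\Lambda,\varsigma,m$, such that*
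$$\sup_{B_1}|\nabla u|\le C\big(\sup_X|\nabla u|\big)^\vartheta\big(\sup_{B_2}|\nabla u|\big)^{1-\vartheta}.$$

Theorem 2 answers Question 1 of [LM], and $u=x_1x_2$ shows that $n-2$ is the sharp threshold. Theorem 1 replaces $e^{CN^2}$ by a power of $N$. I do not obtain Lin's exponent $\alpha=2$.

**Method.** Zelditch [Z] continues eigenfunctions to the complex domain through a smoothing kernel and treats their frequency as a polynomial degree. He then studies the logarithm of a tempered sum of squares of the continuations. A Lipschitz metric has no Grauert tube, so his theorems do not apply here, but there is a formal resemblance. The heat regularisation of $u$ is entire, and our main object is the logarithm $M$ of the tempered sum of squares (3) of its Taylor coefficients.

Convexity properties of $M$ force points of nearly constant degree onto a codimension-two graph. The squared flatness of this graph is controlled by the *relative* loss of degree. A constant factor is therefore lost only when the degree falls by a fixed proportion.

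I use ideas from limiting Carleman weights [KSU], the Gaussian frequency [P], the inductions of [Lo, LM], the control of flatness by a monotone quantity [NV2], and stopping-time graphs [DS, Le].

**Quoted results.** The first two follow from [GL], applied to $u-u(x)$, and interior estimates.

**(D)** For $x\in B_{5/4}$ and $0<r\le s\le\frac12$,
$$\operatorname{osc}_{B(x,s)}u\le(2s/r)^{CN}\operatorname{osc}_{B(x,r)}u,\qquad \sup_{B_2}|\nabla u|\le e^{CN}\operatorname{osc}_{B(x,1/2)}u .$$

**(F)** Let $x_0\in B_1$, choose coordinates with $A(x_0)=I$, and let $\rho_0$ be small. For $|x-x_0|,r\le\rho_0$ there is a frequency $\mathcal F(x,r)\in[0,CN]$, nondecreasing in $r$. If $s\le r$ and $\mathcal F(x,4r)\le d$, then
$$\log\frac{\operatorname{osc}_{B(x,r)}u}{\operatorname{osc}_{B(x,s)}u}=\int_s^r\mathcal F(x,\rho)\frac{d\rho}\rho+O\big(\rho_0d+\log(2+d)\big).$$

**(NV)** Theorem 1 holds with some constant $C(n,\Lambda,N)$ in place of $CN^\alpha$ [NV]. We use this only for bounded $N$.

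## 2. A maximum principle along planes

Let $\Omega$ be a closed annulus centred at $0$ and containing $\Omega_0=\{\frac12\le|y|\le2\}$. Suppose that $\mathcal LU:=\operatorname{div}(A\nabla U)=0$ and $|A-I|+|\nabla A|\le L$ on $\Omega$. Put
$$\omega=y/|y|,\qquad d\lambda=U^2|y|^{-2\tau}dy .$$

**Lemma 1.** *Let $K\ge2$ and let $\chi$ be a cutoff. Suppose that the $1/K$-neighbourhood of $\operatorname{supp}\chi$ lies in $\Omega$, and that there $\|\chi\|_{C^2},\|\Psi\|_{C^3}\le K$ and*
$$D^2\Psi(\omega,\omega)+D^2\Psi(e,e)\ge1\quad\text{for all unit }e\perp\omega. \tag{1}$$
*There is $C=C(n,\Omega)$ such that, if $K^C(1+L\tau)\le b\le K^{-C}\tau$, then*
$$\int\chi^2e^{2b\Psi}d\lambda\le K^C\int_Ye^{2b\Psi}d\lambda,$$
*where $Y$ is the $1/\tau$-neighbourhood of $\operatorname{supp}\nabla\chi$.*

Condition (1) says that $\Psi$ is strictly subharmonic on every 2-plane through $0$.

*Proof.* Implicit constants are at most powers of $K$. Put $\phi=-\tau\log|y|+b\Psi$, $f=e^\phi\chi U$, $\mathcal Q=\int|\nabla f|^2+\tau^2f^2$, and
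$$S=\mathcal L+A\nabla\phi\cdot\nabla\phi,\qquad Z=-2A\nabla\phi\cdot\nabla-\Delta\phi .$$
Then $e^\phi\mathcal L(\chi U)=Sf+Zf+O(L\tau|f|)$. Call a term negligible if it is
$$O\big(\|Sf\|\mathcal Q^{1/2}+(1+L\tau+b^2/\tau)\mathcal Q\big).$$
For Lipschitz $\psi$, integrating $\psi fSf$ by parts shows that
$$\tau\int\psi\,(|\nabla\phi|^2f^2-|\nabla f|^2)\quad\text{is negligible.}\tag{2}$$
Rellich's identity for the Lipschitz field $A\nabla\phi$ gives, up to negligible terms,
$$2\langle Sf,Zf\rangle=4\int D^2\phi(\nabla f,\nabla f)+D^2\phi(\nabla\phi,\nabla\phi)f^2 .$$

Here $D^2\phi=\tau|y|^{-2}(2\omega\otimes\omega-I)+bD^2\Psi$, and the tangential part of $\nabla\phi$ is $O(b)$. Apply (2) with $\psi=|y|^{-2}$ and with $\psi=D^2\Psi(\omega,\omega)$. Up to negligible terms, the right side becomes
$$8\tau\int|y|^{-2}(\partial_\omega f)^2+4b\int D^2\Psi(\nabla f,\nabla f)+D^2\Psi(\omega,\omega)|\nabla f|^2 .$$
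By (1) and $b\le K^{-C}\tau$, this is at least $2b\|\nabla f\|^2$. By (2) with $\psi=1$, that is at least $cb\mathcal Q$ up to negligible terms.

Absorbing the negligible terms gives $cb\mathcal Q\le\|e^\phi\mathcal L(\chi U)\|^2$. Conclude by Caccioppoli's inequality on balls of radius $1/\tau$, on which $\phi$ varies by a bounded amount. ∎

**Lemma 2.** *Let $e_1,\dots,e_{n-1}$ be unit vectors with $|e_1\wedge\dots\wedge e_{n-1}|\ge\delta$. There are $\Omega$, $\kappa>0$ and $C$, depending only on $n,\delta$, such that with $\Omega^+=\{y\in\Omega:\max_i\omega\cdot e_i\ge\kappa\}$,*
$$\lambda(\Omega_0)\le e^{-b}\lambda(\Omega)+e^{Cb}\lambda(\Omega^+)\qquad\text{if }C(1+L\tau)\le b\le\tau/C.$$

*Proof.* Let $e_n$ be a unit normal to the $e_i$. On the lune $\{\omega\cdot e_i\le0\text{ for all }i<n\}$, the spherical Hessian of $\sum_{i<n}\omega\cdot e_i$ is $\sum_{i<n}|\omega\cdot e_i|$ times the metric. It vanishes only at $\pm e_n$, where $-(\omega\cdot e_n)^2$ is strictly convex. Hence, for small $c_1,c_2,\kappa$, the function
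$$\sum_{i<n}\omega\cdot e_i-c_1(\omega\cdot e_n)^2-c_2\log^2|y|$$
is strictly subharmonic on planes through $0$ wherever $\max_{i<n}\omega\cdot e_i\le4\kappa$.

Choose $\Omega$ so wide that the values of this function near $\partial\Omega$ are at least $1$ below its minimum on $\Omega_0$. Apply Lemma 1 to a large multiple of it, cutting off near $\partial\Omega$ and where $2\kappa\le\max_{i<n}\omega\cdot e_i\le3\kappa$. ∎

**Lemma 3.** *Let $\Omega=\{\frac18\le|y|\le8\}$, let $\Sigma$ be a 2-plane through $0$, and let $z_0\in\Sigma$ with $|z_0|=1$. If $\kappa$ is small and $\kappa^{-C}(1+L\tau)\le b\le\kappa^C\tau$, then*
$$\lambda(\Omega_0)\le e^{-b}\lambda(\Omega)+e^{b/\kappa}\lambda\big(B(z_0,\kappa)\cup\{y\in\Omega:\operatorname{dist}(y,\Sigma)\ge\kappa^4\}\big).$$

*Proof.* Write $y=(y',y'')\in\Sigma\times\Sigma^\perp$. Let $G$ be the positive Green function of $\Omega\cap\Sigma$ with pole $z_0$, and put
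$$\Psi=C_1G(y')+|y'|^2+\kappa^{-3}|y''|^2 .$$
Where $|y'-z_0|\ge\kappa/8$ we have $|D^2G|\le C\kappa^{-2}$. There the left side of (1) is at least $4$ on $\Sigma$, and hence at least $1$ for $|y''|\le4\kappa^4$.

In this region $0\le\Psi\le C\log(1/\kappa)$. If $C_1$ is large, then $\Psi\ge100$ on $\Omega_0$, while $\Psi\le66$ near $\partial\Omega$. Apply Lemma 1 with $K=\kappa^{-9}$. Cut off near $\partial\Omega$, where $\kappa/4\le|y'-z_0|\le\kappa/2$, and where $2\kappa^4\le|y''|\le3\kappa^4$. ∎

## 3. Proof of Theorem 2

Work in the setting of (F). Say that $B=B(x,\rho)$ has *type* $d\ge1$ if $|x-x_0|+\rho/\varepsilon\le\rho_0$ and $\mathcal F(y,\rho/\varepsilon)\le d$ whenever $|y-x|\le\rho/\varepsilon$. Balls centred in $B$ of radius at most $\rho/2$ inherit the type.

**Claim.** Given $\delta>0$, let $\varepsilon$, $1/d$ and $\rho_0$ be small enough. Then $\{a\in B:\mathcal F(a,\rho)\ge(1-\varepsilon)d\}$ lies within $\delta\rho$ of a $k$-plane.

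Otherwise this set contains points $a_0=0,a_1,\dots,a_{n-1}$, each at distance at least $\delta\rho$ from the affine span of its predecessors. Take $e_i=a_i/|a_i|$ in Lemma 2. Rescale so that $\rho$ is a small constant depending on $\delta$. Then $|y-a_i|\ge2\rho$ on $\Omega$, and $\min_i|y-a_i|\le(1-c_\delta)|y|$ on $\Omega^+$.

Write $o(d)$ for errors whose ratio to $d$ tends to $0$ with $\varepsilon,1/d,\rho_0$. By (F),
$$\log\operatorname{osc}_{B(a_i,s)}u=d\log s+c_i+o(d),\qquad\rho\le s\le\varepsilon^{-1/2}.$$
Comparing the largest balls gives $c_i=c_0+o(d)$. Normalise $c_0=0$. Then $U=u-u(0)$ satisfies $|U(y)|\le e^{o(d)}\min_i|y-a_i|^d$ on $\Omega$. With $\tau=d$, we get
$$\lambda(\Omega)\le e^{o(d)},\qquad\lambda(\Omega^+)\le e^{-c_\delta d}.$$
The maximum principle and local boundedness on a ball of radius $1/d$ give $\lambda(\Omega_0)\ge e^{-o(d)}$. This contradicts Lemma 2 with $b$ a small fixed multiple of $d$, which is allowed because $L\le C\rho_0$. The claim follows.

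Put $q=1-\varepsilon/2$. If $\mathcal F(z,\rho)<(1-\varepsilon)d$, then (F) and inclusion of balls show that $B(z,\varepsilon^3\rho)$ has type $qd$, provided $d>d_0$ and $\rho_0$ is small. So $B$ is covered by $C\delta^{-k}$ balls of radius $\delta\rho$ and type $d$, together with $C_\varepsilon$ balls of radius $\varepsilon^3\rho$ and type $qd$.

Let $\mathsf C(d,a)\le1$ be the supremum, over balls of type $d$, of
$$\rho^{-\varsigma}\mathcal H_\infty^\varsigma\{x\in B:|\nabla u|<e^{-a}\rho^{-1}\operatorname{osc}_Bu\}.$$
By (F), the oscillation on each covering ball is at least $e^{-Cd}\operatorname{osc}_Bu$. Choose $\delta$ with $C\delta^{\varsigma-k}\le\frac14$. Then
$$\mathsf C(d,a)\le\tfrac14\mathsf C(d,a-C_1d)+C_1\mathsf C(qd,a-C_1d)\qquad(d>d_0).$$

For $d\le d_0$ and $a\ge C_1$, the same holds without the last term, after decreasing $\rho_0$ and increasing $C_1$. Indeed, as $\rho_0\to0$, normalised solutions subconverge in $C^1$ to nonconstant harmonic functions of bounded doubling. By (NV), the critical set of a limit is covered by $C(d_0)\delta_1^{-k}$ balls of radius $\delta_1$, and its gradient is bounded below outside them. Choose $\delta_1$ with $C(d_0)\delta_1^{\varsigma-k}\le\frac14$.

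Induction on $a$ now gives $\mathsf C(d,a)\le e^{\beta(a_0-a/d)}$. This is trivial for $a\le a_0d$. For $a>a_0d$ the inductive step requires
$$\tfrac14e^{\beta C_1}+C_1e^{\beta C_1/q}e^{-\beta(1/q-1)a_0}\le1,$$
which holds if $\beta$ is small and then $a_0$ is large.

Finally, cover $B_1$ by boundedly many such balls of fixed radius and type $CN$. One of them meets $X$ in content at least $cm$. The estimate above and (D) give $\sup_X|\nabla u|\ge e^{-CN}\sup_{B_2}|\nabla u|$. By the definition of $N$, this is Theorem 2. ∎

## 4. The logarithmic sum of squares

We turn to Theorem 1. Fix a point of $B_1$, move it to $0$, and arrange $A(0)=I$ and $u(0)=0$. Multiply $u$ by a fixed cutoff equal to $1$ near $0$. We consider $|x|\le\sqrt{t_0}$ and $0<t\le t_0=c(n,\Lambda)N^{-C_*}$, where $C_*=C_*(n)$ is chosen last.

Let $\gamma$ be the standard Gaussian measure, and let $G_t$ be the Gaussian density of covariance $tI$. Put
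$$v(y)=u(x+\sqrt tA(x)^{1/2}y)-\bar u(x,t),\qquad H(x,t)=\|v\|^2,\qquad M=\log H,$$
where $\bar u$ makes $\int v\,d\gamma=0$ and norms are in $L^2(\gamma)$. If $A(x)=I$, the Hermite expansion gives
$$H(x,t)=\sum_{|\beta|\ge1}\frac{t^{|\beta|}}{\beta!}|\partial^\beta F_t(x)|^2,\qquad F_t=u*G_t\in\mathcal O(\mathbb C^n).\tag{3}$$
The Hermite component $\Pi_jv$ corresponds to the Taylor part of degree $j$ of $F_t(x+\sqrt t\,\cdot)$. This correspondence, the Bargmann transform, commutes with derivatives and translations. Put $\mathcal N=y\cdot\nabla-\Delta=\sum j\Pi_j$.

**Errors.** By (D), $|v(y)|\le(2+2|y|)^{CN}\|v\|$. Thus the region $|y|\ge CN$ contributes boundedly to moments, and the cutoff region contributes $O(e^{-c/t})$. Interior $H^2$ estimates on balls of radius $1/(1+|y|)$, and the equation, give
$$\|(1+|y|)^4D^iv\|\le CN^C\|v\|\quad(i\le2),\qquad\|\Delta v\|\le CN^C\sqrt t\,\|v\|,$$
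with exponents depending only on $n$. We choose $t_0$ so that every error of the form $CN^C\sqrt t$ below is at most $t^{1/3}$.

When working at a point $a$, we *freeze*: we use $A(a)$ in place of $A(x)$ for $|x-a|\le CN^C\sqrt t$. The bounds above persist. Differentiating the Gaussian density along the segment of matrices shows that the normalised quadratic integrals we use change by $O(t^{1/3})$. We then make $A(a)=I$. This linear change is $I+O(\sqrt{t_0})$, which is below every angular tolerance used, and we suppress it.

**Frequency.** Let $\sigma=\log t$, $\nu_0=\langle\mathcal Nv,v\rangle/H\ge1$ and $\mathrm{Var}=\|(\mathcal N-\nu_0)v\|^2/H$. Since $\partial_\sigma v=\frac12(\mathcal N+\Delta)v$ modulo constants,
$$\partial_\sigma M=\nu_0+O(t^{1/3}),\quad\partial_\sigma\nu_0=\mathrm{Var}+O(t^{1/3}),\quad\partial_\sigma\bar u=O(t^{1/3}H^{1/2}).$$
Therefore $\nu=\nu_0+t^{1/4}$ satisfies
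$$\partial_\sigma\nu\ge\mathrm{Var}+\tfrac18t^{1/4},\qquad\nu\le d_{\max}:=CN^C.\tag{4}$$
The errors $O(t^{1/3})$ always refer to the present unit of length. They are small compared both with $1$ and with the increase of $\nu$ over $[t,2t]$.

Say that $B(x,\rho)$ has *class* $d\in[1,d_{\max}]$ if $|x|+\rho/\varepsilon\le\sqrt{t_0}$ and
$$\nu\big(y,\rho^2/(\varepsilon^2d)\big)\le d\quad\text{whenever }|y-x|\le\rho/\varepsilon .$$
Balls centred in $B(x,2\rho)$ of radius at most $\rho/2$ inherit the class.

Fix $r$, and let $\mu$ be $r^{-2}$ times Lebesgue measure on the $r$-neighbourhood of $\mathcal C$. Put
$$\Phi(d)=\sup\{\rho^{-k}\mu(B(x,\rho)):B(x,\rho)\text{ has class }d\}.$$
This is finite and nondecreasing in $d$.

**Proposition.** *There are dimensional constants $\varepsilon,d_0,c,C$ such that, for $d>d_0$ and $q=1-\varepsilon/2$,*
$$\Phi(d)\le\tfrac12\Phi(d)+C\Phi(qd)+C\sum_{j\ge1,\ 2^{cj}\le d}2^{Cj}\Phi(2^{-cj}d)+C.$$

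*Proof of Theorem 1.* In a ball of class $d_0$ we have $H(x,2s)\le C(d_0)H(x,s)$ for $s=c(d_0)\rho^2$. By Chebyshev's inequality, half of the Gaussian mass of $(u-u(x))^2$ then lies in the ball. So the doubling of $u$ is bounded there, and (NV) gives $\Phi(d_0)\le C$.

The Proposition and induction give $\Phi(d)\le C'd^p$, once $p=p(n)$ is so large that $Cq^p+C\sum_j2^{(C-cp)j}\le\frac14$. The ball $B(0,\varepsilon\sqrt{t_0})$ has class $d_{\max}$. In the original coordinates, $CN^C$ such sets cover $B_1$. ∎

It remains to prove the Proposition. Fix a ball $B$ of class $d>d_0$ and take its radius as the unit of length. Put
$$\mathsf n(x,R)=\nu(x,R^2/d)/d,\qquad S_R=\{x\in\varepsilon^{-1/2}B:\mathsf n(x,R)\ge1-\varepsilon\}.$$
For $x\in\varepsilon^{-1}B$ and $R\le1/\varepsilon$, the function $\mathsf n\le1$ increases with $R$. In this range, differentiating $H$ and using $\|\nabla v\|^2=\nu_0H$ gives
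$$|\nabla_xM(x,R^2/d)|\le Cd/R.\tag{5}$$
Comparing the increments of $M$ over $[R^2/d,4R^2/d]$ at two points gives
$$\mathsf n(y,R)\le\mathsf n(x,2R)+C|x-y|/R.\tag{6}$$
In particular, if $z\in2B\setminus S_s$ and $s\le1$, then $B(z,\varepsilon^3s)$ has class $qd$. So every ball $B'$ of radius $O(s)$ satisfies
$$\mu(B'\cap2B\setminus S_s)\le C_\varepsilon s^k\Phi(qd).\tag{7}$$

Finally, suppose that $\mathsf n(a,R),\mathsf n(a',R)\ge1-\varepsilon'$, where $\varepsilon'\ge\varepsilon$ and $|a-a'|\le R\le\varepsilon^{-1/2}$. Apply (5) at radius $R/\sqrt{\varepsilon'}$ and integrate down in $\sigma$ to get
$$|M(a,t)-M(a',t)|\le C\sqrt{\varepsilon'}\,d\qquad(R^2/d\le t\le2R^2/d).\tag{8}$$

## 5. Points of nearly constant frequency

Fix $a$, $R$ and $t\in[R^2/10d,\,10R^2/d]$, and freeze at $a$. For a large constant $T$ and $|h|\le R$, put
$$\theta=\theta(a,R)=d\,[\mathsf n(a,TR)-\mathsf n(a,R/T)],$$
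$$f(h,s)=M(a+h,s)-M(a,s),\qquad\mathcal E(h)=1+\theta+|h|^2/t .$$
All times below are comparable to $t$, and $T$ is large enough that the window defining $\theta$ contains them. With $\nu=\nu(a,t)$ we then have
$$M(a,s)=M(a,t)+\nu\log(s/t)+O(1+\theta).\tag{9}$$
Since $H(x,s)=\frac12\iint(u(y)-u(y'))^2G_s(y-x)G_s(y'-x)$, Hölder's inequality shows that
$$h\mapsto f(h,s)+|h|^2/s\quad\text{is convex.}\tag{10}$$

**Lemma 4.** *Let $s$ lie between $t_1$ and $t_2$, whose ratio is not in $(\frac12,2)$. Then*
$$f\Big(\frac{s-t_2}{t_1-t_2}h,\,s\Big)\le\frac{\log(s/t_2)}{\log(t_1/t_2)}f(h,t_1)+C\mathcal E(h).\tag{11}$$
*Consequently, for each $K\ge2$ and $T\ge T(K)$,*
$$-f(h,t)\le\frac4K|f(-h,t)|+C_K\mathcal E(h).\tag{12}$$

*Proof.* Along a line $x=x_1+\zeta s$, with $s=e^\sigma$, consider
$$W(y,y')=u(x+\sqrt sy)-u(x+\sqrt sy')\in L^2(\gamma\otimes\gamma).$$
Let $D=\sqrt s\,\zeta\cdot(\nabla_y+\nabla_{y'})$. Then
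$$\partial_\sigma W=(S+Z)W+\tfrac12\Delta W,\qquad S=\tfrac12(\mathcal N+D+D^*),\quad Z=\tfrac12(D-D^*).$$
The relations $\partial_\sigma D=D/2$, $[\mathcal N,D]=-D$ and $[D,D^*]=2s|\zeta|^2$ give $\partial_\sigma S+[S,Z]=-s|\zeta|^2$.

Put $\bar S=\langle SW,W\rangle/\|W\|^2$. Up to errors $O(t^{1/3})$,
$$\partial_\sigma M=2\bar S,\qquad\partial_\sigma\bar S=2\frac{\|(S-\bar S)W\|^2}{\|W\|^2}-s|\zeta|^2 .$$
So along the line, $M+2s|\zeta|^2$ is within $O(1)$ of a convex function of $\sigma$. Take the line through $(a+h,t_1)$ and $(a,t_2)$, and subtract (9). This gives (11).

Now apply (11) with $(t_1,s,t_2)=(t,Kt,K^2t)$, and then with $(Kt,t,t/K)$. We obtain
$$f(\kappa h,t)\le\tfrac14f(h,t)+C_K\mathcal E(h),\qquad\kappa=K/(K+1)^2 .$$
By (10), $0\le f(\kappa h,t)+\kappa f(-h,t)+C\mathcal E(h)$. Together these give (12). ∎

Let $U=u(a+\cdot)-u(a)$. The bound on $\partial_\sigma\bar u$ gives $H(a,s)\le\int U^2G_s\le2H(a,s)$. Let $p_s$ be the probability measure proportional to $U^2G_s$, and put $I(h,s)=\int e^{h\cdot y/s}dp_s$. Bounding the translated mean by Cauchy–Schwarz gives
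$$e^{-|h|^2/2s}I(h,s)-e^{|h|^2/s}\le e^{f(h,s)}\le2I(h,s).\tag{13}$$
The same holds if $u(a)$ is replaced by $\bar u(a,s)$.

**Lemma 5.** *Assume $\nu\ge d/2$ and $1+\theta\le cd$. Choose the unit of length so that $2\nu t=1$, and put*
$$d\lambda=\frac{U^2}{H(a,t)}\int_0^\infty\Big(\frac ts\Big)^\nu G_s\frac{ds}s\,dy=c_*U^2|y|^{-2\nu-n}dy .$$
*Then $c_*=e^{-\nu+O(\log d)}/H(a,t)$. For each annulus $\Omega$ there are $T_1,C$ such that*
$$\lambda(\Omega_0)\ge e^{-C(1+\theta)},\qquad\lambda|_\Omega\le e^{C(1+\theta)}\int_{t/T_1}^{T_1t}p_s\frac{ds}s .$$

*Proof.* The substitution $\xi=|y|^2/2s$ gives a Gamma integral with parameter $\nu+n/2$. Stirling's formula gives $c_*$. At least half of this integral comes from $\nu/4\le\xi\le4\nu$, which with (9) gives the upper bound.

For $t\le s\le2t$, apply (9) at $2s$ and at $s/2$:
$$\int e^{\xi/2}dp_s\le2^\nu e^{C(1+\theta)},\qquad\int e^{-\xi}dp_s\le2^{-\nu}e^{C(1+\theta)}.$$
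By Chebyshev's inequality, $p_s(\Omega_0)\ge\frac12$. Integrating in $s$ gives the lower bound. ∎

**Lemma 6.** *Assume the hypotheses of Lemma 5, and let $e_1,\dots,e_{n-1}$ be as in Lemma 2. For some $i$ and all $0\le w\le R$,*
$$f(we_i,t)\ge c\,dw/R-C\mathcal E(we_i).$$
*The constants, and the required size of $T$, depend only on $n,\delta$.*

*Proof.* Here $L\tau\le1$. Apply Lemma 2 with $b=C'(1+\theta)$ and $C'$ large. It gives $\lambda(\Omega^+)\ge e^{-C(1+\theta)}$. So for some $i$ and some $s\in[t/T_1,T_1t]$,
$$p_s\{y\cdot e_i\ge cR\}\ge e^{-C(1+\theta)}.$$
If $dw/R\ge C\mathcal E(we_i)$, then (13) gives the assertion at time $s$. Otherwise it follows from (5). Transfer it to time $t$ by (11), with $t_1=t$ and $t_2=2T_1t$ or $t/2T_1$. ∎

**Lemma 7.** *Given $\delta>0$, let $\varepsilon$ be small and $d_0$ large. For $z\in B$ and $s\le1$, the set $S_{s/\delta}\cap B(z,s/\delta)$ lies within $\delta s$ of a $k$-plane $V(z,s)$.*

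*Proof.* Otherwise choose $a_0,\dots,a_{n-1}$ in this set, each at distance at least $\delta s$ from the affine span of its predecessors. Apply Lemma 6 at $a_0$, in the directions of $a_i-a_0$, with $R=C_\delta s$ and $C_\delta$ large. Since $\theta\le\varepsilon d$, some $i$ satisfies $f(a_i-a_0,R^2/d)\ge c_\delta d$. This contradicts (8). ∎

## 6. The graph

We choose constants in this order: $T$ (from now on dimensional), a small $\varepsilon_1$, a large $J$, and then $\delta$, $\varepsilon$, $d_0$. Write $\delta'$ for any quantity $C(n,\varepsilon_1)\delta$.

For $z\in B$ and dyadic $s\le1$, consider four conditions:

1. $s\ge10r$.
2. $z\in S_s$.
3. $S_s\cap B(z,s)$ is not within $\varepsilon_1s$ of any $(k-1)$-plane.
4. $V(z,s)$ makes an angle at most $\varepsilon_1$ with $\mathbb R^k$.

If condition 3 fails, cover the set in it by $C\varepsilon_1^{1-k}$ balls of radius $\varepsilon_1s$. With (7), this gives
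$$\mu(B(z,s))\le\big(C\varepsilon_1\Phi(d)+C_\varepsilon\Phi(qd)\big)s^k.\tag{14}$$

If no point satisfies conditions 1–3 at $s=1$, the required bound on $\mu(B)$ follows from (7), (14), or $r>1/10$. Otherwise take such a point $z_*$ and choose coordinates with $V(z_*,1)=\mathbb R^k$. Let $\pi$ be the orthogonal projection onto $\mathbb R^k$.

Let $r_z$ be the largest dyadic $s\le1$ at which some condition fails. Call $(z,s)$ *alive* if $r_z<s\le1$. Define the 1-Lipschitz function
$$\ell(x)=\min\Big(1,\ \inf_{(z,s)\text{ alive}}(|x-\pi z|+s)\Big)\ge10r .$$

**Lemma 8.** *There is a smooth $g:\mathbb R^k\to\mathbb R^2$, supported in $\{|x|\le6\}$, with graph $\Gamma(x)=(x,g(x))$, such that:*

- *$|g|\le\delta'$, $|\nabla g|\le C\varepsilon_1$ and $|D^2g|\le\delta'/\ell$;*
- *if $(z,s)$ is alive, then $\Gamma$ is within $\delta's$ of $V(z,s)$ over $B(\pi z,100s)$;*
- *$\mathsf n(\Gamma(x),R)\ge1-\varepsilon-C\ell(x)/R$ wherever $\ell(x)<1$.*

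*Proof.* Any two alive pairs satisfy $|z-z'|\le C(|\pi z-\pi z'|+s+s')$. To see this, use conditions 2 and 4 at the dyadic scale comparable to $|z-z'|$.

Suppose also that $s\asymp s'$ and $|\pi z-\pi z'|\le Cs$. Then both planes approximate the set in condition 3, so they are $\delta's$-close at scale $s$.

Take a Whitney partition of unity $\psi_j$ on balls $B(x_j,\ell(x_j)/10)$ of bounded overlap. If $\ell(x_j)<1$, choose an alive pair $(z_j,s_j)$ with $s_j\asymp\ell(x_j)$ and $|\pi z_j-x_j|\le2\ell(x_j)$. Let $L_j$ be the affine map with graph $V(z_j,s_j)$. Otherwise put $L_j=0$. Set $g=\sum\psi_jL_j$.

Closeness of neighbouring planes gives the derivative bounds. For the second assertion, compare $V(z_j,s_j)$ with $V(z,s)$ through the planes $V(z_j,2^is_j)$; the errors form a geometric series. The case $(z_*,1)$ gives $|g|\le\delta'$. Finally, $\Gamma(x)$ is within $C\ell(x)$ of $S_{C\ell(x)}$, so (6) gives the last assertion. ∎

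For dyadic $R$, call $(x,R)$ *regular* if $R\le1$ and $\ell\le R/J$ on $B(x,100R)$. Write $\theta(x,R)=\theta(\Gamma(x),R)$. By Lemma 8 and monotonicity of $\mathsf n$,
$$\sum_{R\le1}\int_{\{\ell\le R/J\}}\frac{\theta(x,R)}d\,dx\le C(\varepsilon+1/J).\tag{15}$$

Let $X_R$ be any $R$-separated set of points with $|x|\le20$, $\ell(x)\le10R$ and $(x,R)$ irregular. Then
$$\sum_{R\le10}\#X_R\cdot R^k\le C_J.\tag{16}$$
Indeed, for $R\le1$ each such point is within $100R$ of the centre of a ball of radius $R/2J$ on which $R/2J\le\ell\le200R$. A given point satisfies these two inequalities for only $O(\log J)$ dyadic values of $R$.

## 7. The graph has small energy

Write $\delta_h^2g(x)=g(x+h)+g(x-h)-2g(x)$.

**Lemma 9.** *Let $(x_0,R)$ be regular, $t=R^2/d$ and $m(x)=M(\Gamma(x),t)$. Let $|x-x_0|\le50R$ and $|h|\le R/2$. Then*
$$c\,\frac dR|\delta^2_hg(x)|\le\delta_h^2m(x)+C\big(1+\theta(x,R)+|h|^2/t\big).\tag{17}$$
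*There is also a dimensional $\varepsilon_0>0$ with the following property. If $|h|\le2\sqrt t$ and $\Theta:=\sum_{j=-1}^1\theta(x+jh,R)\le\varepsilon_0$, then*
$$\frac dR|\delta_h^2g(x)|\le C\sqrt\Theta.\tag{18}$$

*Proof.* Let $a=\Gamma(x)$, and let $e$ be a vertical unit vector. Apply Lemma 6 to $e$ and the horizontal basis $e_1,\dots,e_k$, at any time $s\in[t,2t]$.

The index it provides cannot be horizontal. If it were, a small fixed $c_1$ would give $f(c_1Re_i,s)\ge c_2d$. But $a+c_1Re_i$ is within $C\varepsilon_1R$ of the graph, so (5) and (8) bound this quantity by $C(\varepsilon_1+\sqrt{\varepsilon+1/J})d$. Hence, for every vertical $w$ with $|w|\le R$,
$$f(w,s)\ge c\,d|w|/R-C\mathcal E(w).\tag{19}$$
Put $b_\pm=\Gamma(x\pm h)-a$ and $w=b_++b_-=(0,\delta_h^2g(x))$. Then (19) at $w/2$, together with (10), gives (17).

For (18), use (4) to choose $s\in[t,2t]$ at which $\mathrm{Var}\le C\Theta$ at all three points. Normalise $s=1$, $a=0$ and $\|v\|=1$. For some integer $j\asymp d$, the polynomial $P=\Pi_jv$ satisfies $\|v-P\|\le C\sqrt\Theta$. The analogous statement holds at each $b=b_\pm$. Write $\gamma_b$, $c_b$, $H_b$ for the Gaussian measure, mean and variance there.

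*The weights are comparable.* The square of a Hermite component is even. So at least a third of the mass of $(v-c_b)^2\gamma_b$ lies in $\{b\cdot(y-b)\le0\}$, where $\gamma\ge c\gamma_b$. Since $|c_b|\le C$, this gives $H_b\le C$, and thus $\int v^2e^{b\cdot y}d\gamma\le C$. By evenness at $0$, the set $\{|b\cdot y|\ge K\}$ has $v^2\gamma$-mass at most $C(e^{-K}+\Theta)$.

Given $\delta_1>0$, take $K$ large and $\varepsilon_0$ small. Then there is a cutoff $\chi$, supported where both $|b_\pm\cdot y|\le2K$, such that
$$|\nabla\chi|\le C,\qquad\|\chi v-P\|+\|\chi-1\|\le\delta_1 .$$

*Subtracting the Euler relations.* Both $y\cdot\nabla v-\nu_0(0)v$ in $L^2(\gamma)$ and $(y-b)\cdot\nabla v-\nu_0(b)(v-c_b)$ in $L^2(\gamma_b)$ have norm $O(\sqrt\Theta)$. Subtract them on $\operatorname{supp}\chi$ and add over $b=b_\pm$. For some constants $\alpha_1,\alpha_2$,
$$\|\partial_w(\chi v)-\alpha_1\chi v-\alpha_2\chi\|\le C_K\sqrt\Theta+C|w| .$$
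Recall that $\|\Pi_i\partial_wF\|\le|w|\sqrt{i+1}\,\|\Pi_{i+1}F\|$. Applying $\Pi_j$ and $\Pi_0$ gives $|\alpha_1|+|\alpha_2|\le C_K\sqrt\Theta+C|w|\sqrt d$. Applying $\Pi_{j-1}$ then gives
$$\|\partial_wP\|\le C_K\sqrt\Theta+C|w|(1+\delta_1\sqrt d).$$

*The vertical derivative is large.* It remains to show that $\|\partial_eP\|\ge c\sqrt d$ for vertical unit vectors $e$, with $c$ independent of $\delta_1$. By (19), (13) and (5), there is a dimensional $K_1$ with
$$\int v^2e^{K_1y\cdot e/\sqrt d}d\gamma\ge10,\qquad\int v^2e^{2K_1y\cdot e/\sqrt d}d\gamma\le C .$$
So $\{y\cdot e\ge\sqrt d/K_1\}$ carries a fixed amount of the mass of $v^2\gamma$, and hence of $P^2\gamma$. The identity $\int(y\cdot e)^2P^2d\gamma=\|P\|^2+2\|\partial_eP\|^2$ finishes the proof. ∎

Let $\operatorname{avg}$ denote the mean value, and put
$$\beta(x_0,\rho)=\rho^{-1}\operatorname*{avg}_{x\in B(x_0,\rho)}\ \operatorname*{avg}_{|h|\le\rho}|\delta_h^2g(x)| .$$
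For regular $(x_0,R)$, with $t=R^2/d$, let $\varrho(x_0,R)$ be the largest $\rho\le R$ such that $\operatorname{avg}_{B(x_0,\rho)}\theta(\cdot,R)\ge\rho^2/t$. For irregular pairs put $\varrho=R$.

**Lemma 10.** *If $\rho\ge\max(\varrho(x_0,R),\sqrt t)$, then $\beta(x_0,\rho)\le C\rho/R$. If also $\rho\le2\sqrt t$, then*
$$\beta(x_0,\rho)^2\le\frac Cd\operatorname*{avg}_{B(x_0,4\sqrt t)}\theta(\cdot,R).$$

*Proof.* We may assume $\rho\le R/10$, so the pair is regular. Normalise $t=1$. Apply (12) to $b_+$, and bound $|f(-b_+)-f(b_-)|$ by (5) and (17). This gives
$$m(x)-m(x+h)\le\frac CK\sum_\pm|m(x\pm h)-m(x)|+C_K(1+\theta(x,R)+|h|^2),$$
where $C$ is independent of $K$.

Let $\mathcal O(\rho')$ be the mean of $|m(x)-m(x')|$ over $x,x'\in B(x_0,\rho')$. By symmetry, it is twice the mean of the positive part. Fixing $K$ large, we obtain
$$\mathcal O(\rho')\le\tfrac1{18}\mathcal O(3\rho')+C\rho'^2\qquad(\rho\le\rho'\le R/4).$$
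For $R/4\le\rho'\le R$, (5) gives $\mathcal O(\rho')\le Cd\le C\rho'^2$. By iteration, $\mathcal O(\rho')\le C\rho'^2$ on all of $[\rho,R]$. Averaging (17) proves the first assertion.

Now let $\rho\le2$. Then $\mathcal O(10)$ and the mean of $\theta$ over $B(x_0,10)$ are bounded. By (17),
$$\delta^2_hm(x)\ge-C(1+\theta(x,R))\qquad(|h|\le1).$$
Average this over $h$, once with centre $x$ and once with centre $x+h$. This gives $|m(x)-\bar m|\le C(1+\theta(x,R))$ on $B(x_0,4)$, for a constant $\bar m$.

Thus (17) gives $\sqrt d\,|\delta_h^2g|\le C\Theta$ when $\Theta>\varepsilon_0$, and (18) applies otherwise. Average and use Cauchy–Schwarz. ∎

**Lemma 11.** $\displaystyle\int|\nabla g|^2\le C(\varepsilon+1/J)+C_J\delta'$.

*Proof.* Apply Plancherel's theorem to the double average of $\delta_h^2g$, taken without absolute values. It gives
$$\int|\nabla g|^2\le C\iint\beta(x,\rho)^2\,\frac{d\rho}\rho\,dx .$$
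By Lemma 8, $\beta\le\delta'\min(1,\rho/\ell(x))$ and $\|\beta(\cdot,\rho)\|_2\le\delta'/\rho$. So the regions $\rho\le\ell(x)$ and $\rho\ge1$ contribute at most $\delta'$.

For $\ell(x)<\rho<1$, take the largest dyadic $R$ with $\max(\varrho(x,R),R/\sqrt d)\le\rho$. Then $\rho/2<R\le1$, and by maximality one of two cases occurs.

*Case $\rho<2R/\sqrt d$.* By the second part of Lemma 10 and (15), these pairs contribute at most $C(\varepsilon+1/J)$.

*Case $\rho<\varrho(x,2R)$.* Here $\beta\le\min(\delta',C\rho/R)$. For fixed $x$ and $R$, the integral in $\rho$ is at most
$$C\min\big(\delta',\ \varrho(x,2R)^2/R^2\big).$$
By (16), irregular pairs $(x,2R)$ contribute at most $C_J\delta'$.

For the regular pairs at a scale $R'$, choose a disjoint Vitali subfamily $B_i$, of radii $\varrho_i$, from the balls $B(x,\varrho(x,R'))$. Then
$$\int_{\rm regular}\varrho(x,R')^2dx\le C\sum_i\varrho_i^{k+2}\le\frac{CR'^2}d\int_{\{\ell\le R'/J\}}\theta(x,R')\,dx .$$
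Divide by $R'^2$ and sum using (15). ∎

## 8. Away from the graph

Call a regular pair $(x,R)$ *$\eta$-quiet* if $R\le\eta^{10}$ and
$$\mathsf n(\Gamma(x'),R/\eta^{10})-\mathsf n(\Gamma(x'),\eta R)\le\eta^{10}\quad\text{for all }x'\in B(x,20R).$$
This property persists when $\eta$ increases.

**Lemma 12.** *There are dimensional constants $c_0,C_0$ with the following property. Let $(x,R)$ be $\eta$-quiet with $\eta$ small. Let $|\pi z-x|\le2R$ and $R/2\le\operatorname{dist}(z,\Gamma)\le3R$.*

*(a) If $\eta\ge d^{-1/20}$ and $\kappa=\eta^{c_0}$, then $B(z,c\varepsilon\kappa R)$ has class $C\kappa d$.*

*(b) If $\eta=d^{-C_0}$, then $\nabla u(z)\ne0$.*

*Proof.* Let $a=\Gamma(x')$ be a nearest point of the graph to $z$. Choose $t$ with $2\nu(a,t)t=|z-a|^2$, and normalise $a=0$ and $|z|=1$. Put $h_i^\pm=\Gamma(x'\pm\eta Re_i)-a$ for $i\le k$.

For each such $h$, the $\sigma$-derivative of $M(a+h,\cdot)-M(a,\cdot)$ varies by $O(\eta^{10}d)$ over the quiet range. By (5), the function itself is $O(\eta^{10}d)$ on the top unit $\sigma$-interval. Hence
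$$|f(h_i^\pm,s)|\le\eta^9d\qquad(s\asymp t).\tag{20}$$

By (17) in case (a), and by (18) in case (b), $|h_i^++h_i^-|\le C\eta^2$. Since $a$ is a nearest point, $z\cdot h_i^\pm\le|h_i^\pm|^2/2$. So $z$ is within $C\eta$ of a unit vector $z_0$ in the 2-plane $\Sigma=\{h_1^+,\dots,h_k^+\}^\perp$.

(a) By (13) and (20), $I(h_i^\pm,s)\le e^{C\eta^2d}$. If $c_0$ is small, Chebyshev's inequality and Lemma 5 give
$$\lambda\{y\in\Omega:\operatorname{dist}(y,\Sigma)\ge\kappa^4\}\le e^{-c\kappa^4\eta d}.$$
Apply Lemma 3 with $b=\eta^2d$. Since $1+\theta\le2\eta^{10}d$, it yields $\lambda(B(z_0,\kappa))\ge e^{-\eta d}$. Therefore
$$\int_{B(z_0,\kappa)}U^2\ge H(a,t)e^{\nu-C\kappa d}.$$
Since $\lambda(\Omega)\le e^{C(1+\theta)}$, the integral of $U^2$ over $B((1-4\kappa)z_0,\kappa)$ is smaller than that over $B(z_0,\kappa)$ by a factor $e^{-c\kappa d}$. So the same lower bound holds for $\min_c\int_{B(z_0,5\kappa)}(U-c)^2$.

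Let $|z'-z|\le\kappa$ and $\kappa t\le s\le4\kappa t$. The preceding bound gives $M(z',s)\ge M(a,t)+\nu-C\kappa d$. Conversely,
$$\sup_y\frac{G_s(y-z')}{G_t(y)}=(t/s)^{n/2}e^{|z'|^2/2(t-s)}\le e^{\nu+C\kappa d}.$$
Thus $M(z',s)=M(a,t)+\nu+O(\kappa d)$. It follows that $\nu(z',\kappa t)\le C\kappa d$, which proves (a).

(b) By (4), some $s\in[t,(1+1/d)t]$ has $\mathrm{Var}\le Cd^2\eta^{10}$. Renormalise so that $s=1$ and $\|v\|=1$. Then $\|v-P\|\le Cd\eta^5$, where $P=\Pi_jv$ and $|z|^2=2j+O(1)$.

Translation by $h$ is $e^{\partial_h}$, and its Taylor series gives $\|\Pi_ie^{\partial_h}\|\le C$ when $|h|^2(i+1)\le1$. Keeping the degrees $j$ and $j-1$ in (3), we get
$$e^{f(h,s)}\ge1+\|\partial_hP\|^2-Cd\eta^5\qquad(h=h_i^+).$$
Since $|h|\asymp\eta\sqrt d$, (20) gives $\|\nabla_{\Sigma^\perp}P\|\le C\eta$. So $P$ is within $C\eta$ of a polynomial on $\Sigma$.

Also $\|\Delta P\|\le\|\Delta v\|\le\eta$, and $\Delta\Delta^*\ge1$ in each Hermite degree. Hence, with a complex coordinate $\zeta$ on $\Sigma$,
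$$\|v-P_0\|\le d^C\eta,\qquad P_0=\operatorname{Re}(c_1\zeta^j),\qquad|c_1|^22^jj!\asymp1 .$$

On $B(z,d^{-1/2})$ the Gaussian density is comparable to $e^{-j}$, and $P_0$ has $C^2$ norm at most $d^Ce^{j/2}$. Stirling's formula gives $|\nabla P_0(z)|\ge ce^{j/2}$. The interior gradient estimate for
$$\mathcal L(v-P_0)=-\operatorname{div}((A-I)\nabla P_0)$$
gives $|\nabla(v-P_0)(z)|\le d^C\eta e^{j/2}$. Take $C_0$ large. ∎

## 9. Proof of the Proposition

Split $B$ into sets $Z_1,\dots,Z_4$, according to the first of conditions 1–4 that fails at $r_z$.

**The sets $Z_1,Z_3,Z_4$.** By Besicovitch's theorem, each is covered by $C(n)$ families of disjoint balls $B(z,r_z)$ centred in it. If $r_z<1$, then $z$ is within $\delta'r_z$ of the graph, so its ball contains the graph over $B(\pi z,r_z/2)$. These projected balls are therefore disjoint, and $\sum r_z^k\le C(n)$ in each family.

For $Z_1$ we have $r_z<10r$, so $\mu(Z_1)\le C$. For $Z_3$, (14) gives
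$$\mu(Z_3)\le C\varepsilon_1\Phi(d)+C_\varepsilon\Phi(qd).$$

For $z\in Z_4$, condition 3 holds at $r_z$. It forces $r_z<1$ and makes $V(z,r_z)$ $\delta'$-close in angle to $V(z,2r_z)$. Thus on $B(\pi z,r_z/2)$, the map $g$ is $\delta'r_z$-close to an affine map of slope at least $\varepsilon_1/2$. By Poincaré's inequality, $\int|\nabla g|^2\ge c\varepsilon_1^2r_z^k$ over that ball. Lemma 11 gives
$$\mu(Z_4)\le C\varepsilon_1^{-2}(\varepsilon+1/J+C_J\delta')\Phi(d).$$
With our order of constants, the coefficients of $\Phi(d)$ for $Z_3$ and $Z_4$ add up to at most $\frac12$.

**The set $Z_2$ near the graph.** Each $z\in Z_2$ lies outside $S_{r_z}$, and $r_z\ge c(\ell(\pi z)+\operatorname{dist}(z,\Gamma))$. The points with $\operatorname{dist}(z,\Gamma)\le\ell(\pi z)$ are covered by the balls $B(\Gamma(x_j),C\ell(x_j))$ with $|x_j|\le6$. Since $\sum\ell(x_j)^k\le C$, (7) bounds their mass by $C_\varepsilon\Phi(qd)$.

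**The set $Z_2$ away from the graph.** The remaining points are covered by the pieces
$$Q(x,R)=\{z\in B:|\pi z-x|\le R,\ R\le\operatorname{dist}(z,\Gamma)<2R\}.$$
Here $R\in[5r,10]$ is dyadic, and $x$ runs over an $R$-separated set with $\ell(x)\le3R$.

We claim that
$$\sum_{(x,R)\text{ not }\eta\text{-quiet}}R^k\le C_J\,\eta^{-C}.\tag{21}$$
Irregular pairs are controlled by (16), and the scales $R>\eta^{10}$ contribute $O(\log(1/\eta))$. For any other pair in the sum, (6) gives a ball of radius $c\eta^{11}R$, within $21R$ of $x$, on which
$$\mathsf n(\Gamma(\cdot),2R/\eta^{10})-\mathsf n(\Gamma(\cdot),\eta R/2)\ge\eta^{10}/2 .$$
Since $0\le\mathsf n\le1$ is monotone, a given point satisfies this for at most $C\eta^{-11}$ dyadic values of $R$. This proves (21).

Fix a small dyadic constant $\eta_0$ and sort the pieces into three kinds.

- The pieces that are not $\eta_0$-quiet contain total $Z_2$-mass at most $C\Phi(qd)$, by (7) and (21).
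- The $d^{-C_0}$-quiet pieces have $\mu$-mass zero, by Lemma 12(b).
- Every other piece is $\eta$-quiet but not $\eta/2$-quiet, for some dyadic $\eta\in[d^{-C_0},\eta_0]$. Apply Lemma 12(a) with $\eta^{1/(20C_0)}$ in place of $\eta$. It gives $\mu(Q(x,R))\le C\eta^{-C}\Phi(\eta^cd)R^k$, where $c>0$ is dimensional and $\eta^cd\ge1$.

Sum over the last kind using (21), add all the contributions, and take the supremum over balls $B$ of class $d$. This proves the Proposition, and with it Theorem 1. ∎
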